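# The quantitative Steinitz theorem with optimal radius: A proof of the Bárány–Katchalski–Pach diameter conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the convex hull of a set in $\mathbb R^d$ contains the unit ball. We prove that some $2d$ of its points have a convex hull containing the concentric ball of radius $c/\sqrt d$, where $c>0$ is an absolute constant. The order of the radius is optimal. By polarity, the diameter of an intersection of convex sets is witnessed by $2d$ of the sets up to a factor $C\sqrt d$, as Bárány, Katchalski, and Pach conjectured in 1982. The best earlier bounds lose a factor of order $d^2$. The proof assumes no symmetry. It combines linear programming with estimates for the projection of a random vector onto a polyhedron.

# Part I: Introduction

## 1. Overview

A classical theorem of Steinitz says that an interior point of a convex hull in $\mathbb R^d$ is already interior to the hull of $2d$ of the points. The cross-polytope shows that $2d$ cannot be lowered. The theorem does not say how deep the point lies in the smaller hull. This paper determines that depth up to a constant factor.

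### 1.1. Main results

Write $\mathbb B$ for the Euclidean unit ball.

**Theorem 1.1 (Quantitative Steinitz theorem).** *If $Q\subset\mathbb R^d$ and $\operatorname{conv}Q\supset\mathbb B$, then some $Q'\subset Q$ with at most $2d$ points satisfies $\operatorname{conv}Q'\supset (c/\sqrt d)\,\mathbb B$. The constant $c>0$ is absolute.*

**Corollary 1.2 (Helly's theorem for the diameter).** *If finitely many closed convex sets in $\mathbb R^d$ have an intersection of diameter at most one, then at most $2d$ of them have an intersection of diameter at most $C\sqrt d$.*

*Proof.* Helly's theorem covers the empty intersection, so assume that every set $K_i$ contains the origin. The hull of the union of the polars $K_i^\circ$ contains $\frac12\mathbb B$. Apply Theorem 1.1 to this union, keep one set for each selected point, and take polars again. ∎

The proof is not algorithmic, and we make no attempt to estimate $c$.

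### 1.2. Intuition

Suppose that $d+k$ weighted points generate a zonotope containing a ball. Carathéodory's theorem cancels their sum with $d$ more points, which gives a solution with $2d+k$ points. One can halve the excess $k$ at the price of a constant factor, but repeating this step $\log d$ times destroys the bound.

We therefore argue by contradiction. If $2d$ points do not suffice, then no perturbation of the weights lets us cancel the sum with $d-k$ points. Consequently, certain linear programs have only $O(k)$ active constraints, and a random vector can be made feasible by a correction of squared length $O(k)$. This rigidity allows us to replace an expensive selection with a cheap one after each reduction of the excess. The losses do not accumulate, and eventually the excess vanishes.

### 1.3. Outline of paper

Sections 2–3 review earlier work and fix notation. Part II (§§4–6) develops the tools. Part III (§§7–10) constructs the selections and proves Theorem 1.1.

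## 2. Related work and historical context

### 2.1. Quantitative Steinitz and Helly theorems

Bárány, Katchalski, and Pach [2] proved Theorem 1.1 with radius $d^{-2d}$, and they conjectured Corollary 1.2. Naszódi [11] settled their companion conjecture on volume by selecting a good basis and completing it with Carathéodory's theorem. We use the same division of the $2d$ points.

Brazitikos [3] obtained the first polynomial bound for the diameter. Almendra-Hernández, Ambrus, and Kendall [1] reached the order $d^2$. For the Steinitz problem, Ivanov and Naszódi [6] proved the radius $1/(5d^2)$. They also showed that the order $1/\sqrt d$ cannot be exceeded, and they conjectured Theorem 1.1. Ivanov [5] obtained the order $1/d$ when $Q$ has $O(d)$ points.

### 2.2. Sparsification

We depend on the work of Reis and Rothvoss on partial coloring [12] and on zonotopes [13]. In particular, Lemma 4.3 adapts their volume argument. We also use a spectral estimate of Jambulapati, Reis, and Tian [7]. Friedland [4] has applied sparsification with linear constraints to functional Helly theorems.

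### 2.3. Origins

Rothvoss [14] introduced the projection of a random vector as a tool in discrepancy theory. Counting active constraints by Gaussian integration by parts is familiar from shape-restricted regression [9]. The determinant arguments in §5 are variants of Lewis's lemma [8].

## 3. Preliminaries

### 3.1. Basic definitions

In any dimension, $\square$ is the cube $[-1,1]^n$, $\gamma$ is the standard Gaussian measure, and $g$ is a standard Gaussian vector. The support function of $K$ is $h_K$. Products, absolute values, positive and negative parts, and inequalities of vectors are coordinatewise. The letter $\Pi$ denotes an orthogonal projector.

After passing to a finite subset and rescaling, we may assume that $Q$ is finite and that
$$\operatorname{conv}Q\supset\sqrt d\,\mathbb B .$$

A *system* $\lambda$ is a finite indexed family of points $v_j\in Q$, called *atoms*, with weights $\lambda_j\ge0$. Repetition is allowed. To add systems, we add their weights if they live on the same family, and otherwise we concatenate them. Let $\#\lambda$ count the positive weights, and let $A_\lambda$ be the matrix with columns $\lambda_jv_j$. Put
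$$V\lambda=\sum\nolimits_j\lambda_jv_j,\qquad m(\lambda)=\sum\nolimits_j\lambda_j,\qquad Z(\lambda)=A_\lambda\square,\qquad N_\lambda=h_{Z(\lambda)}.$$
We call $m(\lambda)$ the *mass*, and we also apply $V$ to signed weights. A *basis* is a system of $d$ linearly independent atoms with positive weights.

A system is *balanced* if $V\lambda=0$. A *completion* of $\lambda$ is a system $\pi$ for which $\lambda+\pi$ is balanced. It is *basic* if its atoms are linearly independent. Some completion of least mass is basic. If the atoms of $\lambda$ span $\mathbb R^d$, then after a small generic increase of its weights every basic completion is a basis.

The *cost* of $\lambda$ is the least value of $m(\lambda+\pi)$ over completions $\pi$. By linear programming duality,
$$\operatorname{cost}(\lambda)=\max_{\zeta\in Q^\circ}\sum\nolimits_j\lambda_j\,(1-\langle v_j,\zeta\rangle).\tag{3.1}$$
Thus the cost is monotone and sublinear. Moreover, $Z(\lambda)\subset2\operatorname{cost}(\lambda)\operatorname{conv}Q$.

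A system $\lambda$ *covers* a matrix $A$ *with defect $k$* if $\operatorname{rank}(A-A_\lambda\Gamma)\le k$ for some $\Gamma$ whose rows have norm at most one. When no defect is mentioned, it is zero, and then $A\mathbb B\subset Z(\lambda)$.

### 3.2. The standing hypothesis

For a balanced system, $Z(\lambda)$ lies in $2m(\lambda)$ times the hull of the atoms. It therefore suffices to refute the following hypothesis for some absolute constant $L_*$.

> **(H)** No balanced system $\lambda$ has $\#\lambda\le2d$, $Z(\lambda)\supset\mathbb B$, and $m(\lambda)\le L_*$.

We assume (H) from §6 onward, and we distinguish two kinds of constants.

- The letters $C$ and $c$ denote absolute constants, which may change between occurrences.
- A quantity called *bounded* in a hypothesis is at most some parameter $L$. In a conclusion or a proof, it is at most a function of $L$. Each statement holds once $L_*$ exceeds a function of $L$. We write $L$ for any bounded quantity.

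The constants $C$ and $c$ never depend on $L$. In each of our inductions, the bounds in the induction hypothesis stay fixed.

### 3.3. Technical background

We use Anderson's inequality, the Gaussian correlation inequality [15], and the following results.

**(F1)** [12] For each $\alpha$ there is $C(\alpha)$ with this property. If $K\subset\mathbb R^n$ is symmetric and convex, $\gamma(K)\ge e^{-\alpha n}$, and $Y$ is a subspace with $\dim Y\ge3n/4$, then some point of $C(\alpha)K\cap Y\cap\square$ has at least $n/2$ coordinates equal to $\pm1$.

**(F2)** [13] For $a_i\in\mathbb R^n$, there are weights $w_i\ge0$, at most $Cn$ of them nonzero, such that $\sum w_i|\langle a_i,\zeta\rangle|$ is within a factor of two of $\sum|\langle a_i,\zeta\rangle|$ for all $\zeta$.

**(F3)** [13] Let $K$ be a symmetric convex body, and put $Z_t=\sum t_i[-a_i,a_i]$. If $t\ge0$ has independent random coordinates, then
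$$\mathbb P\{Z_t\subset K\}\ge\operatorname{vol}\{y:y+Z_{\mathbb Et}\subset K\}/\operatorname{vol}K.$$

**(F4)** [13] Let $p,\varepsilon\in(0,\frac12]$ and $n\ge\varepsilon^{-2}\log_2(1/p)$. Suppose that $W$ is convex, $\varepsilon\square\subset W\subset\square$, and each coordinate section of $W$ fills at least a fraction $p$ of the corresponding section of $\square$. Then $\operatorname{vol}(W\cap-W)\ge2^{-5n}$.

**(F5)** [7] If $P_1,\dots,P_n$ are positive semidefinite $r\times r$ matrices, $\sum P_i\preceq I$, and $n\ge Cr$, then $\gamma\{z:\|\sum z_iP_i\|\le\sqrt{r/n}\}\ge e^{-Cn}$.

**(F6)** [10] Each symmetric convex body in $\mathbb R^n$ admits an ellipsoid such that either set can be covered by $e^{Cn}$ translates of the other.

A symmetric convex subset of $\mathbb R^n$ is *large* if it contains $K\cap Y$, where $K$ is symmetric and convex, $\gamma(K)\ge e^{-Cn}$, and $Y$ is a subspace of codimension at most $n/100$. Together with the two Gaussian inequalities, (F1) yields the following principle.

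**Proposition 3.1 (Partial coloring).** *Let $K$ be an intersection of at most ten large sets, let $J$ contain at least half of the coordinates, and let $s\in[0,1]^J$. Then some $w\in[-1,1]^J$ has at least $|J|/2$ coordinates equal to $\pm1$ and satisfies $sw\in CK$.*

# Part II: Tools

Section 4 studies polyhedra with few active constraints. Section 5 introduces a way to compare systems up to an error of small rank. Section 6 draws the first consequences of (H).

## 4. Polyhedra with few active constraints

A symmetric polyhedron $K$ is *$k$-simple* if its normal cone has dimension at most $k$ at every point of $K\cap\square$. Coordinate sections inherit this property. Let $\varphi$ be the increasing function that carries a standard normal variable to a uniform variable on $[-\frac1{10},\frac1{10}]$. It is odd and $\frac1{10}$-Lipschitz.

**Lemma 4.1 (Random projection).** *Let $q_j>0$, let $e_j$ be unit vectors with $\sum q_je_je_j^T\preceq I$, and put $f_j=\varphi(\langle e_j,g\rangle)$. Let $K$ be $k$-simple, and let $u$ be the point of $K\cap\square$ nearest to $f$ in the norm $\|y\|_q^2=\sum q_jy_j^2$. Then $\mathbb E\|f-u\|_q^2\le k$.*

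*Proof.* Put $\Delta=f-u$ and $T=\{j:|u_j|=1\}$. Work in orthonormal coordinates for $\|\cdot\|_q$. The derivative $\nabla f$ has operator norm at most $\frac1{10}$, and its $j$th row has norm at most $\sqrt{q_j}/10$.

Almost everywhere, $\nabla\Delta=P\,\nabla f$, where $P$ projects onto the span of the normal cone of $K\cap\square$ at $u$. This span consists of the coordinate directions in $T$ and at most $k$ further dimensions. Let $g_t$ be a copy of $g$ with correlation $t$. Since $\langle u,\Delta\rangle_q\ge0$, the Gaussian covariance identity gives
$$\mathbb E\|\Delta\|_q^2\le\mathbb E\langle f,\Delta\rangle_q=\int_0^1\mathbb E\operatorname{tr}\big[\nabla f(g_t)^TP\,\nabla f(g)\big]\,dt\le\frac1{100}\Big(k+\mathbb E\sum_{j\in T}q_j\Big).$$
On $T$ we have $|\Delta_j|\ge\frac12$, so the last sum is at most $4\|\Delta\|_q^2$. ∎

**Lemma 4.2 (Size of the feasible set).** *Let $K\subset\square\subset\mathbb R^n$ be closed, symmetric, and convex, and suppose that $\mathbb E\operatorname{dist}^2(\varphi(g),K)\le k$.*

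(a) *Uniform random signs $\sigma$ satisfy $\mathbb E\operatorname{dist}^2(\sigma/20,K)\le k$.*

(b) *If $k\le cn$, then $K$ is large.*

(c) *For $\tau>0$ and $k\le c(\tau)n$, we have $\gamma(C(\tau)K+\tau^3\sqrt n\,\mathbb B)\ge\frac12$.*

*Proof.* For (a), condition on the signs of $g$ and use Jensen's inequality.

For (c), clip the coordinates of $g$ at a high level $\Lambda$. The clipped vector is the conditional mean, given $g$, of $\Lambda\sigma$ for suitably coupled uniform signs. Hence its mean squared distance from $20\Lambda K$ is at most $400\Lambda^2k$. Choose $\Lambda$ first and then $c(\tau)$, and apply Markov's inequality.

For (b), note that $K+\sqrt{2k}\,\mathbb B$ has volume at least $5^{-n}/2$. Apply (F6) in the span of $K$, and write the semiaxes as $a_i\sqrt n$, allowing zeros. The two coverings imply
$$\prod\nolimits_i\big(a_i+\sqrt{2k/n}\big)\ge c^n\qquad\text{and}\qquad\prod\nolimits_i\max\{a_i,1\}\le C^n .$$
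If $k/n$ is small, all but $n/100$ of the $a_i$ therefore exceed an absolute constant. Let $Y$ be the span of those axes. A ball of radius $c\sqrt n$ in $Y$ is covered by $e^{Cn}$ translates of $K$, and each translate meets $Y$ in volume at most $\operatorname{vol}(K\cap Y)$. Thus $K\cap Y$ has Gaussian measure at least $e^{-Cn}$ in $Y$. ∎

The next lemma passes from linear constraints to constraints on absolute values.

**Lemma 4.3 (Absolute values).** *Let $1/n\le\tau\le c$, and let $K\subset\mathbb R^n$ be compact, symmetric, and convex, with $\gamma(K+\tau^3\sqrt n\,\mathbb B)\ge e^{-\tau n}$. Then the following set is large, with a constant independent of $\tau$:*
$$\Big\{z:\ \Big|\sum\nolimits_iz_i|y_i|\Big|\le\sqrt\tau\,\|y\|_1+\tau^{-2}h_K(y)\ \text{ for all }y\Big\}.$$

*Proof.* There are at most $e^{C\tau n}$ integer vectors with $\ell_1$ norm at most $\tau^2n$. By rounding toward zero, we can therefore cover $\tau^3\sqrt n\,\mathbb B$ with that many translates of $\tau^2\square$. Anderson's inequality shows that $K'=K+\tau^2\square$ has $\gamma(K')\ge e^{-C\tau n}$.

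Put $K_1=\tau^{-3/2}K'$. The inequality $\gamma(y+K')\ge e^{-\|y\|_2^2/2}\gamma(K')$ and a maximal packing show that $\sqrt n\,\mathbb B$ is covered by $e^{C\tau n}$ translates of $2\tau^{-1/2}K'=2\tau K_1$. Hence $\operatorname{vol}(K_1+\square)\le e^{C\tau n}\operatorname{vol}K_1$.

Apply (F3) to $K_1+\square$ and the box with half-sides $1+z_i$, where $z$ is uniform on a coordinate section of $\square$. With probability at least $e^{-C\tau n}$, we have $\sum z_i|y_i|\le h_{K_1}(y)$ for all $y$. Add $\varepsilon\|y\|_1$ to the right side, with $\varepsilon=C\sqrt\tau$, and apply (F4) to the resulting set of points $z\in\square$. Finally, $h_{K_1}(y)=\tau^{-3/2}h_K(y)+\sqrt\tau\|y\|_1$, and dilation by an absolute constant preserves largeness. ∎

## 5. Comparison up to small rank

For a matrix $X$ with $d$ rows, define
$$\Phi_\lambda(X)=\sum\nolimits_j\lambda_j\|X^Tv_j\|_2,\qquad S_\lambda(X)=\sum\nolimits_j\lambda_j\frac{X^Tv_jv_j^TX}{\|X^Tv_j\|_2},$$
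omitting zero terms. We write $\lambda\preceq_k\pi$ if every $X$ admits a projector $\Pi$ of corank at most $k$ with $\Phi_\lambda(X\Pi)\le\Phi_\pi(X)$.

These relations can be added and composed, and the subscripts then add. Deleting $k$ atoms from the right side adds $k$ to the subscript.

**Lemma 5.1 (Comparison rules).**

(a) *If $\lambda\preceq_k\pi$, then*
$$\Phi_\lambda(X)\le\Phi_\pi(X)+k\|S_\lambda(X)\|\quad\text{for all }X.\tag{5.1}$$
*Conversely, (5.1) implies $\lambda\preceq_{2k}2\pi$. In particular, $\lambda\preceq_k\pi+\frac12\lambda$ implies $\lambda\preceq_{4k}4\pi$.*

(b) *Suppose that $\pi$ covers a matrix with columns $a_i$ with defect $k$. Let $\omega\ge0$, and let $j\ge0$ be an integer. Every $X$ admits $\Pi$ of corank at most $k+j$ with*
$$\sum\nolimits_i\omega_i\|\Pi X^Ta_i\|_2\le\|\omega\|_2\,(j+1)^{-1/2}\,\Phi_\pi(X).$$

*Proof.* (a) The first claim follows from $\Phi_\lambda(X)=\operatorname{tr}S_\lambda(X)$ and $\operatorname{tr}\Pi S_\lambda(X)\le\Phi_\lambda(X\Pi)$.

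For the converse, assume $k\ge1$ and fix $t>\Phi_\pi(X)/k$. Minimize $\Phi_\lambda(XM^{1/2})-\frac t2\log\det M$ over $0\prec M\preceq I$. The first-order condition says that $S_\lambda(XM^{1/2})\preceq tI$, with equality on the eigenspaces where $M$ is less than one. By (5.1), the trace of this matrix is at most $2kt$. So $M$ has at most $2k$ eigenvalues less than one, and the projector onto the remaining eigenspace satisfies $\Phi_\lambda(X\Pi)\le2kt$. Let $t$ decrease to $\Phi_\pi(X)/k$.

(b) After we project out $k$ dimensions, the matrix with columns $X^Ta_i$ has nuclear norm at most $\Phi_\pi(X)$. Projecting out its $j$ leading singular directions leaves Frobenius norm at most $\Phi_\pi(X)/\sqrt{j+1}$. Apply Cauchy–Schwarz. ∎

When the larger system is a basis, the comparison has an explicit description.

**Lemma 5.2 (Factorization).** *Let $\mu\preceq_k\beta$, where $\beta$ is a basis. There are numbers $p_i\in(0,2]$ with $\sum p_i\le4k+\frac12$, and vectors $\psi_i\in\mathbb B\subset\mathbb R^r$ with $r\le4k$ and $\frac12I\preceq\sum p_i\psi_i\psi_i^T\preceq I$, such that the $i$th column of $A_\mu$ equals*
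$$A_\beta\,(H_i+E_i+p_iW\psi_i).$$
*Here $W$ is a fixed matrix, and the matrices $H,E$ with columns $H_i,E_i$ satisfy*
$$\sum\nolimits_i|H_{ji}|\le C\qquad\text{and}\qquad\sum\nolimits_iE_{ji}^2/p_i\le C\quad\text{for every }j.$$
*Consequently, if $\mu$ covers $A$ with defect $l$, then $C\beta$ covers $A$ with defect $l+8k$.*

*Proof.* Put $G=A_\beta^{-1}A_\mu$. Choose a set $J$ of $r\ge0$ rows of $G$, and a matrix $\Psi$ with $r$ columns and rows $\psi_i\in\mathbb B$, to maximize $5^{-r}|\det(G_J\Psi)|$. Write $D=G_J\Psi$. Optimality in $\psi_i$ shows that the $i$th column of $D^{-1}G_J$ is $p_i\psi_i$, where $p_i\ge0$ and $\|\psi_i\|_2=1$ whenever $p_i>0$. Hence $\sum p_i\psi_i\psi_i^T=I$, so $p_i\le1$ and $\sum p_i=r$.

Deleting a row does not improve the objective. Each row of $D$ therefore lies at distance at least $5$ from the span of the others, and $\|D^{-1}\|_F^2\le r/25$. At least $3r/4$ singular values of $D$ are thus at least $5/2$. On the other hand, test $\mu\preceq_k\beta$ with the coordinate functionals of $\beta$ indexed by $J$. This gives $\Pi$ of corank at most $k$ for which $\Pi D$ has nuclear norm at most $r$. It follows that $r\le4k$.

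Suppose that $u\in\square$, $G_Ju=0$, and $\sum p_iu_i^2\le\frac12$. Adjoin a row $j$ to $J$, and replace $\psi_i$ by $(\sqrt{1-u_i^2}\,\psi_i,\,u_i)$. The determinant is multiplied by at least $\frac12|(Gu)_j|$, so $|(Gu)_j|\le10$. Dualizing the three constraints on $u$ decomposes the $j$th row of $G$ as required. Where $p_i=0$, set $\psi_i=0$ and increase $p_i$ slightly.

For the last claim, let $\Gamma$ have rows in $\mathbb B$. The rows of $H\Gamma$ have norm at most $C$. So do those of $E\Gamma\Pi$, where $\Pi$ removes the at most $4k$ singular values of $\operatorname{diag}(p)^{1/2}\Gamma$ that exceed one. The remaining term has rank at most $r$. ∎

## 6. Consequences of the standing hypothesis

A system $\rho$ is *adequate* if its cost is bounded and $\mathbb B\subset LZ(\rho)$. For $k\ge1$, a system $\xi$ of bounded cost is *$k$-rigid* if $\#\xi\le d+k$ and some system $\lambda$ of bounded mass satisfies
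$$\#\lambda\le k,\qquad V\lambda\in LZ(\xi),\qquad\mathbb B\subset LZ(\xi+\lambda).$$

### 6.1. Completions of rigid systems

**Proposition 6.1 (Rigidity).** *Let $\xi$ be $k$-rigid.*

(a) *Let $\xi'\ge\xi/L$ be weights of bounded mass on the same atoms. Every completion of $\xi'$ of bounded mass has more than $d-2k$ atoms. If $\xi'$ has bounded cost, its maximizers in (3.1) form a face of dimension less than $2k$.*

(b) *Let $\alpha$ be a basic completion of $\xi$ of bounded mass, padded with zero weights to $d$ independent atoms. Define signed weights $\Delta(u)$ on these atoms by $V\Delta(u)=\frac12A_\xi u$. Then $\{u:|\Delta(u)|\le\alpha\}$ is $4k$-simple.*

(c) *Every completion $\pi$ of $\xi$ of bounded mass satisfies $\xi\preceq_{Ck}C\pi$.*

*Proof.* (a) Write $V\lambda=Vs$ with $|s|\le L\xi$. The system $\xi'+(\lambda-s)/(2L^2)$ has the same sum as $\xi'$ and at most $d+2k$ atoms. Its zonotope contains a ball whose inverse radius is bounded. Now use (H). The claim about the face follows from complementary slackness for an optimal basic completion.

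(b) If $u\in\square$ is feasible, then $\alpha\mp\Delta(u)$ completes $\xi(1\pm u/2)$. By (a), each of these completions has fewer than $2k$ zero weights.

(c) First let $\pi$ be basic. Fix $X$, and put $s=\|S_\xi(X)\|$. Discard the coordinates where $X^Tv_j=0$. Apply Lemma 4.1 to the polyhedron from (b), with $q_j=\xi_j\|X^Tv_j\|_2/s$ and with $e_j$ the direction of $X^Tv_j$. Since $A_\xi u\in2Z(\pi)$, Cauchy–Schwarz gives
$$c\,\Phi_\xi(X)=\mathbb E\langle A_\xi f,Xg\rangle\le2\Phi_\pi(X)+\big(4ks\,\Phi_\xi(X)\big)^{1/2}.$$
Thus $\Phi_\xi(X)\le C\Phi_\pi(X)+Cks$.

A general completion $\pi$ is at least the mean of a random basic completion. That completion has mass at most $2m(\pi)$ with probability at least $\frac12$. Average the last inequality over this event, and apply Lemma 5.1(a). ∎

### 6.2. Linear relations

The next result says that a small linear relation cannot change many weights substantially.

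**Proposition 6.2 (Relations are concentrated).** *Let $\rho$ be adequate, with $\#\rho\le d+n$ and $n\ge1$. If $Vh=0$ and $|h|\le\rho$, then $|h_j|\ge\rho_j/2$ for at most $Cn$ atoms.*

*Proof.* Otherwise, after a change of sign, $h\ge\rho/2$ on a set $J$ for which $|J|/n$ exceeds a large absolute constant. Let $\alpha$ be a basic completion of least mass, padded to $d$ independent atoms. For $y\in\mathbb R^J$, define $\Delta(y)$ on those atoms by $V\Delta(y)=-V(y\rho)$. Put $K=\{y:|\Delta(y)|\le\frac9{10}\alpha\}$.

We claim that $K$ is $2n$-simple. If not, some $y\in K\cap\square$ has $\Delta(y)=-\frac9{10}\alpha$ in more than $n$ coordinates. The system
$$\big(\rho+\tfrac{10}9y\rho+\tfrac12h\big)+\big(\alpha+\tfrac{10}9\Delta(y)\big)$$
is then balanced with at most $2d$ atoms, and its first part is at least $\rho/8$. This contradicts (H).

Fix a small absolute $\eta$, and take a vertex $y$ of $K\cap(1-\eta)\square$. After a change of sign, $y=-1+\eta$ on a set $J'$ with $|J'|\ge|J|/3$. Apply Lemmas 4.1–4.3 to the section of $K\cap\square$ on $J'$, with $\tau$ a small absolute constant. At the vector $(\rho_j\langle v_j,\zeta\rangle)_{j\in J'}$, the support function of this section is at most $N_\alpha(\zeta)$. Proposition 3.1 therefore gives $z\in[-1,1]^{J'}\cap CK$, with at least $|J'|/4$ coordinates equal to $-1$, such that
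$$\sum_{j\in J'}(1+z_j)\rho_j|\langle v_j,\zeta\rangle|\ge\frac12\sum_{j\in J'}\rho_j|\langle v_j,\zeta\rangle|-CN_\alpha(\zeta)\quad\text{for all }\zeta.$$

Consider the balanced system $\rho(1+y+\eta z)+\big(\alpha+\Delta(y+\eta z)\big)$. For small $\eta$, its second part is at least $\alpha/20$. Its zonotope thus contains $cZ(\rho)$. It has at most $2d+n-|J'|/4\le2d$ atoms, which again contradicts (H). ∎

**Corollary 6.3 (Room to remove atoms).** *Let $\#\lambda=n$, and suppose that $b$ covers $aA_\lambda$ with defect $l\ge1$. Assume that $a\lambda+b\le\rho$ for an adequate $\rho$ with $\#\rho\le d+Cn$. If $\tau\le c$ and $l\le\tau^6n/4$, then each of the following conditions defines a large set of points $z\in\mathbb R^n$:*
$$V(z\lambda)\in a^{-1}Z(\rho'),$$
$$\Big|\sum\nolimits_iz_i\lambda_i|\langle v_i,\zeta\rangle|\Big|\le\sqrt\tau\,N_\lambda(\zeta)+Ca^{-1}\tau^{-9/4}N_{\rho'}(\zeta)\quad\text{for all }\zeta.$$
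*Here $\rho'$ is the restriction of $\rho$ to the atoms of $b$.*

*Proof.* On a subspace $Y$ of codimension at most $l$, the covering supplies linear relations $h(z)=(az\lambda,\,-b\,\Gamma z)$ with $|h_j(z)|\le\rho_j\|z\|_2$. Let $F(t)$ be the Gaussian measure in $Y$ of $K_t=\{z\in Y:|h(z)|\le t\rho\}$.

Restrict the Gaussian measure to $K_t$, and let $f_j$ be the resulting density of a nonzero functional $h_j/\rho_j$. This density is the product of a normal density of variance at most one and an even log-concave function. Hence $f_j(t)\le e^{-7t^2/32}f_j(s)$ for $t/2\le s\le3t/4$. Proposition 6.2, applied to $h(z)/t$, gives $\sum_j\int_{t/2}^{t}f_j\le CnF(t)$. Since $F'(t)\le2\sum_jf_j(t)$, integration yields
$$F(t)\ge\exp(-Cne^{-t^2/5})\qquad(t\ge1).$$

Taking $t=1$ proves the first claim. For $t=C\tau^{-1/4}$, we have $\gamma(K_t+2\sqrt l\,\mathbb B)\ge\frac34F(t)\ge e^{-\tau n}$. Moreover, $V(z\lambda)\in ta^{-1}Z(\rho')$ on $K_t$. Lemma 4.3 proves the second claim. ∎

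### 6.3. Quadratic weights

A random combination may have a few large coordinates. The following variant of Lemma 4.1 controls their total cost.

**Lemma 6.4 (Quadratic weights).** *Let $\xi$ be $k$-rigid, and attach a positive semidefinite quadratic form $F_j$ to each atom. Suppose that $\xi$ and the weights $(\operatorname{tr}F_j)_j$ each have cost at most $R$, where $R$ is bounded. Let $Y$ be a subspace of codimension $l$, and put*
$$K=\{u\in Y\cap\square:\ \operatorname{cost}(\xi+F(u))\le2R\}.$$
*Then $\mathbb E\operatorname{dist}^2(\varphi(g),K)\le k+l$.*

*Proof.* Let $u$ be the projection of $f=\varphi(g)$ onto $K$. Put $\Delta=f-u$ and $T=\{i:|u_i|=1\}$. For $\zeta\in Q^\circ$, the matrix $F_\zeta=\sum_j(1-\langle v_j,\zeta\rangle)F_j$ is positive semidefinite with trace at most $R$.

The optimality conditions give $\Delta=tF_\zeta u$ plus a normal vector to $Y\cap\square$. Here $t\ge0$, and $\zeta$ maximizes (3.1) for $\xi+F(u)$. If $t>0$, the cost equals $2R$, so $u^TF_\zeta u\ge R$. In either case, $\langle u,\Delta\rangle\ge tR$.

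The multipliers can be chosen semialgebraically. Near almost every $f$ they are therefore smooth, and $T$ and the maximizing face are constant. Differentiation in $f$ gives $\nabla\Delta=tF_\zeta\nabla u+M$, where Proposition 6.1(a) implies $\operatorname{rank}M\le2k+l+|T|$. Both $\nabla u$ and $\nabla\Delta$ lie between $0$ and $I$. Taking traces on the range of $M$ and on its complement, we find $\operatorname{tr}\nabla\Delta\le2k+l+|T|+tR$. The covariance identity now gives
$$\mathbb E\|\Delta\|_2^2+\mathbb E\,tR\le\mathbb E\langle f,\Delta\rangle\le\tfrac1{100}\,\mathbb E\big(2k+l+4\|\Delta\|_2^2+tR\big).\qquad∎$$

**Remark 6.1.** Proposition 6.1(a) and Lemma 6.4 remain valid when completions and costs are computed within a subset of $Q$. The subset must contain the atoms of $\xi$, and the origin must be interior to its hull. The same applies to §7.

# Part III: Construction

Section 7 reduces the number of atoms in a system while controlling the weight placed on a rigid basis. Section 8 uses this procedure to construct rigid bases and to sharpen them. Section 9 lowers their cost, and §10 completes the proof.

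## 7. Sampling against a rigid basis

Fix a $k$-rigid basis $\xi$ and a vector $p>0$ with $\sum p_i\le Ck$. Let $x\mapsto b(x)$ be a linear map with nonnegative coefficients whose values are weights on the atoms of $\xi$. Suppose that $\operatorname{cost}(\xi+b(p))\le R$, where $R$ is bounded.

We start from $x=p$ and repeatedly shrink the support, keeping $\sum x_i$ fixed. When $x$ has $n$ positive entries, let $U$ index the $\lceil n/2\rceil$ smallest, and put
$$\delta=k/n,\qquad\eta=\delta^{1/40}.$$
Then $x_i\le C\delta$ on $U$.

**Lemma 7.1 (One step).** *Suppose that $n\ge Ck$ and $\operatorname{cost}(\xi+b(x))\le2R$. Let $M\subset\mathbb R^U$ be an intersection of at most nine large sets. There is $z\in\square\cap C\eta^{-1}M$, with at least $|U|/4$ coordinates equal to $-1$, such that*
$$\operatorname{cost}\big(\xi+b(x+xz)\big)\le(1+\eta)\operatorname{cost}\big(\xi+b(x)\big).$$

*Proof.* Put $\Theta(z)=\max_\pm\operatorname{cost}\big(\xi+b(x(1+\eta\pm z))\big)$. We move $z$ from zero, keeping $z\in\square$ and $\Theta(z)\le\Theta(0)$. Suppose that $J=\{i:|z_i|<1\}$ still contains half of $U$. By Proposition 6.1(a), the polyhedron
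$$K=\{y\in\mathbb R^J:\Theta(z\pm\eta y)\le\Theta(0)\}$$
is $8k$-simple. Lemmas 4.1 and 4.2 show that it is large.

Let $C_1\ge1$ be the constant in Proposition 3.1. Apply that proposition with $s_i=\min\{1,C_1(1-|z_i|)/\eta\}$ to obtain $y=sw/C_1\in K\cap M$. Both points $z\pm\eta y$ are permitted. When $|w_i|=1$, either coordinate $i$ moves by $\eta/C_1$ or it reaches $\pm1$ for one choice of sign. For a suitable sign, the potential $\|z\|_2^2+\#\{i:|z_i|=1\}$ therefore grows by at least $c\eta^2|U|$.

The process stops within $C\eta^{-2}$ moves, each of which lies in $\eta M$. Replace $z$ by $-z$ if necessary. ∎

A *run* repeats the update $x\leftarrow x+xz$ until $n\le Ck$. Since $\delta$ grows geometrically, the sum of a fixed positive power of $\delta$ over the run is comparable with its last term. We stop early enough that such sums are small. In particular, $\operatorname{cost}(\xi+b(x))\le2R$ throughout. A run can also preserve $O(k)$ linear functionals of $x$, because a subspace of small codimension is large.

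We need one more feature. Given a matrix $E$ and vectors $\phi_i$ of norm at most two, define
$$\Sigma^E_j(x)=\sum\nolimits_i\frac{x_i}{p_i}\cdot\frac{E_{ji}^2}{p_i},\qquad D^E_j(x)=\Big\|\sum\nolimits_i\Big(\frac{x_i}{p_i}-1\Big)E_{ji}\phi_i\Big\|_2.$$

**Lemma 7.2 (Sampling error).** *Let $w$ be weights on the atoms of $\xi$ with $\operatorname{cost}(w)\le R$, and suppose that $b(x)\ge\Sigma^E(x)w$ for all $x\ge0$. At the price of one large set per step, a run can maintain*
$$\operatorname{cost}\big(D^E(x)w\big)\le C\min\{1,\delta^{1/3}\}\,R .$$

*Proof.* The map $T_jz=\sum_{i\in U}z_i(x_i/p_i)E_{ji}\phi_i$ has squared Frobenius norm at most $C\delta\,\Sigma^E_j(x)$. Apply Lemmas 6.4 and 4.2(b) with $F_j(z)=w_j\|T_jz\|_2^2/(C\delta)$. On the resulting large set, the weights $\|T_jz\|_2w_j\le C\sqrt\delta\,(w_j+F_j(z))$ have cost at most $C\sqrt\delta R$. Multiply by $C/\eta$ and sum over the earlier steps. ∎

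Our first application removes the term of small rank from Lemma 5.2.

**Proposition 7.3 (Exact factorization).** *Let $\mu\preceq_k\beta$, with the notation of Lemma 5.2. Let $\xi\ge\beta$ be a $k'$-rigid basis on the same atoms, where $k'\ge k$ and $\operatorname{cost}(\xi)\le R$. There are weights $b\ge\beta$ on these atoms, and weights $\lambda$ on the atoms of $\mu$, such that*
$$\operatorname{cost}(b)\le CR,\qquad\#\lambda\le Ck',\qquad m(\lambda)=m(\mu),\qquad V\lambda-V\mu\in Z(b).$$
*Moreover, $b$ covers $A_\lambda$ with defect $4k$, and*
$$A_\mu=A_\beta H+A_{b+\lambda}E',\qquad\text{where }\sum\nolimits_i(E'_{ji})^2/p_i\le C\text{ for every }j.\tag{7.1}$$

*Proof.* Put $h_j(x)=\sum_i(x_i/p_i)|H_{ji}|$ and $\lambda=\mu x/p$. Perform a run with $b(x)=(h(x)+\Sigma^E(x))\beta$. Preserve $m(\lambda)$ and $\sum x_i\psi_i$, and invoke Lemma 7.2 with $w=\beta$ and $\phi_i=1$. By (F5), we may also require each step to change $G=\sum x_i\psi_i\psi_i^T$ by at most $C\sqrt\delta/\eta$ in operator norm. At the end, $\frac14I\preceq G\preceq2I$ and $x\le2$.

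Take $b=C(1+h(x)+\Sigma^E(x)+D^E(x))\beta$. The claims about $V\lambda$ and $A_\lambda$ follow directly from the factorization. The factorization also gives
$$A_\beta WG=\sum\nolimits_i\lambda_iv_i\psi_i^T-A_\beta\sum\nolimits_i\frac{x_i}{p_i}(H_i+E_i)\psi_i^T.$$
Since $G\preceq2I$, row $j$ of the last sum has norm at most $h_j(x)+(2\Sigma^E_j(x))^{1/2}$. Hence $C(b+\lambda)$ covers $A_\beta W$. Finally, $\sum_i(p_i\langle y,\psi_i\rangle)^2/p_i\le\|y\|_2^2$ for every $y$, which proves (7.1). ∎

## 8. Frames

We split the ball into an ellipsoid and a small zonotope. A *design* consists of balanced systems $\mu,\nu$ of bounded mass with $\#\nu\le Cd$, a matrix $\Gamma$ with rows in $\mathbb B$, and an integer $\kappa\ge1$, such that
$$\mathbb B\subset L\Big(A_\mu\Gamma\mathbb B+\min\{1,\sqrt{\kappa/d}\}\,Z(\nu)\Big).$$
A *frame of precision $k$* is a basis $\beta$ that satisfies $\mu\preceq_k\beta$ and covers $A_\nu$ with defect $k$. Whenever we use a precision $k\ge1$, the ratio $\kappa/k$ is bounded.

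Dividing $\mu$ and $\nu$ by a bounded number gives a *scaled design*. By Lemma 5.2, a basis $\beta'$ with $\beta\preceq_{Ck}L\beta'$ is a frame of precision $Ck$ for a scaled design.

### 8.1. From frames to rigid bases

**Theorem 8.1 (Completing a frame).** *Let $\beta$ be a frame of precision $k\ge1$, and let $\alpha$ be a completion of $\beta$. Suppose that $m(\alpha+\beta+\mu+\nu)\le R$, where $R$ is bounded. There are weights $b\ge\beta$ on the atoms of $\beta$, a completion $\alpha'$ of $b$ on the atoms of $\alpha$, and a system $\lambda$ such that*
$$\#\lambda\le Ck,\qquad m(b+\alpha'+\lambda)\le CR,\qquad V\lambda\in Z(b).$$
*The system $b+\lambda$ is adequate and covers $A_\mu\Gamma$. In particular, $b$ is $Ck$-rigid.*

*Proof.* For weights on $\beta$, we compute costs within the atoms of $\alpha+\beta$, as Remark 6.1 permits. At the end, any part of the completion that lies on $\beta$ is added to $b$.

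Put $\theta=\min\{1,\sqrt{k/\#\nu}\}$. Call $(b,\lambda)$ an *$n$-solution* if the following hold:

- $b\ge\beta$, $\#\lambda\le n$, and $\operatorname{cost}(b)+m(\lambda)\le C_2R$;
- $V\lambda\in Z(b)$, and $b$ covers $A_\lambda$ with defect $9k$;
- $b+\lambda$ covers $A_\mu\Gamma$, and $\theta Z(\nu)\subset Z(b+\lambda)$.

Here $C_2$ is a sufficiently large absolute constant. Every solution is adequate. By Lemma 5.2, the pair $(C\beta,\mu+\nu)$ is a solution for some $n$. It suffices to turn an $n$-solution into an $n/2$-solution whenever $n/k$ exceeds an absolute constant.

*Step 1: Rigidity at a finer scale.* Fix a small absolute $\varepsilon$, and put $k'=\lceil\varepsilon n\rceil$. If $\#\lambda>k'$, apply Corollary 6.3 with $a=1$, $\rho=b+\lambda$, and a small absolute $\tau$. Proposition 3.1 produces $\lambda'=(1+z)\lambda$ with at most three quarters as many atoms, such that
$$Z(\lambda)\subset2Z(\lambda')+CZ(b)\qquad\text{and}\qquad V\lambda'\in CZ(b).$$
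Also, $2b$ covers $A_{\lambda'}$ with defect $9k$. After $O(\log(1/\varepsilon))$ repetitions, we conclude that $b$ is $k'$-rigid.

Thus $\xi=\beta+b/C_2$ is $k'$-rigid with cost at most $2R$. We keep only $\xi$ and sample afresh. The losses in Step 1 affect the bounds in the definition of rigidity, but they do not affect the costs below.

*Step 2: Sampling $\mu$.* Proposition 7.3 provides $b_1,\lambda_1$, and $E'$. Perform a second run from $p$, with
$$b(x)=\big(h(x)+\Sigma^E(x)\big)\beta+\Sigma^{E'}(x)\,b_1 ,$$
where the last term uses the rows of $E'$ belonging to $b_1$. Preserve the mass of $\lambda_2=\mu x/p$. Let $\phi_i$ be the $i$th row of $\Gamma$ with an entry $1$ appended, and apply Lemma 7.2 to these rows of $E'$ with $w=b_1$.

The matrix $E'$ has $O(k')$ further rows, belonging to $\lambda_1$. For each of them, preserve $\Sigma_j^{E'}(x)$. In the notation of Lemma 7.2, the condition $\|T_jz\|_2\le C\sqrt\delta$ then has Gaussian measure at least $\frac12$. By Gaussian correlation, these conditions together define a large set. We can thus keep $D_j^{E'}(x)\le C$ on all these rows.

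By (7.1), the matrix $(A_{\lambda_2}-A_\mu)[\Gamma\ \ \mathbf 1]$ is covered by $b_2+C\lambda_1$, where $b_2$ lives on $\beta$ and has cost at most $CR$. As in Proposition 7.3, we may assume that $b_2$ covers $A_{\lambda_2}$ with defect $4k$. Since $V\mu=0$, we have $V\lambda_2\in Vs+Z(b_2)$ for some $|s|\le C\lambda_1$. The system $\lambda_2+2C\lambda_1-s$ therefore has its sum in $CZ(b_1+b_2)$. Together with $b_2$, it covers $A_\mu\Gamma$.

*Step 3: Sampling $\nu$.* Up to rank $k$, we have $A_\nu=A_\beta G$ with the rows of $G$ in $\mathbb B$. Perform a run with
$$p_i=\theta^2,\qquad E=\theta G,\qquad b(x)=\Sigma^E(x)\beta,\qquad\lambda_3=\theta\nu x/p.$$
Preserve $m(\lambda_3)$ and the $k$ functionals given by the rank-$k$ error. Apply Lemma 7.2 with $w=\beta$ and $\phi_i=1$. Since $V\nu=0$, at each step $V\lambda_3$ lies in the zonotope of weights on $\beta$ that cost at most $C\delta^{1/3}R$.

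Put $a=\delta^{-1/3}$. Because the current support has at most $\#\nu$ atoms, $a\theta\le1$. Hence $a\lambda_3$ has bounded cost. Add it to $\xi+b(x)$ and to the system that witnesses the rigidity of $\xi$. The result is adequate, with at most $d+C|U|$ atoms.

Up to rank $k$, the columns of $aA_{\lambda_3}$ indexed by $U$ have a coefficient matrix on $\beta$ whose $j$th row has norm at most $a(C\delta\Sigma_j^E(x))^{1/2}\le1+\Sigma_j^E(x)$. So $\xi+b(x)$ covers these columns with defect $k$. We may therefore include the second large set from Corollary 6.3, with $\tau=\delta^{1/8}$. Both $\sqrt\tau/\eta$ and $a^{-1}\tau^{-9/4}/\eta$ are at most $\delta^{1/40}$. One step thus lowers $N_{\lambda_3}$ by at most
$$C\delta^{1/40}\big(N_{\lambda_3}+N_{\xi+b(x)}\big).$$
Summing over the run gives $\theta Z(\nu)\subset2Z(\lambda_3)+Z(b_3)$, where $b_3$ lives on $\beta$ and costs at most $CR$. We enlarge $b_3$, within the same bound, so that $V\lambda_3\in Z(b_3)$ and $b_3$ covers $A_{\lambda_3}$ with defect $k$.

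The pair $\big(C(b_1+b_2+b_3),\ \lambda_2+2C\lambda_1-s+2\lambda_3\big)$ is a $Ck'$-solution. The constants in Steps 2–3 depend on neither $C_2$ nor $\varepsilon$. We can therefore choose $C_2$ large and $\varepsilon$ small to close the induction. ∎

### 8.2. Improving the precision

**Proposition 8.2 (Halving).** *A frame $\beta$ of precision $k\ge1$ can be replaced by a frame of precision $\lfloor k/2\rfloor$ that shares all but $Ck$ of its atoms and has cost at most $C(\operatorname{cost}(\beta)+m(\mu+\nu))$.*

*Proof.* Choose $\Pi$ of corank at most $k$ so that $\beta$ covers $A_\nu\Pi$. Let $\omega_i$ be the norm of the $i$th row of $I-\Pi$. Then $\|\omega\|_2^2\le k$, and $\beta+\omega\nu$ covers $A_\nu$. Lemma 5.1(b) gives $\mu'=\mu+\omega\nu\preceq_{3k}2\beta$.

Theorem 8.1 supplies a $Ck$-rigid basis on the atoms of $\beta$. Apply Proposition 7.3 to $\mu'$ and put $\rho=b+\lambda$. This system has the required cost and $d+n$ atoms, where $n\le Ck$. Let $j=\lfloor k/C_3\rfloor$ for a large absolute $C_3$. Below, $C'$ denotes constants that depend on $C_3$. By (7.1) and Lemma 5.1(b), used with the weights $\sqrt{p_i}$,
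$$\beta+\mu'\preceq_jC'\rho .$$

We now delete $n$ atoms. Give $\ker A_\rho$ the Euclidean structure in which the John ellipsoid of $\ker A_\rho\cap\square$ is the unit ball. The coordinate functionals have norm at most one. John's theorem and the Cauchy–Binet formula give $n$ of them whose matrix has squared determinant at least $n!/n^n$. This matrix has squared Frobenius norm at most $n$. Hence at most $j$ of its singular values lie below $e^{-n/(j+1)}$.

Let $\lambda'$ consist of the corresponding atoms, and let $\beta'$ be the basis that remains. The relations in $\ker A_\rho$ show that $C'\beta'$ covers $A_{\lambda'}$ with defect $j$. Lemma 5.1(b) then gives $\lambda'\preceq_{2j}C'\beta'$, so $\beta+\mu'\preceq_{3j}C'\beta'$. By Lemma 5.2, $C'\beta'$ is a frame of precision $24j\le\lfloor k/2\rfloor$. ∎

**Remark 8.1 (Precision zero).** A bounded number of halvings cannot reach precision zero. If it did, then $\kappa$ would be bounded. The resulting frame $\beta$ would satisfy $A_\mu\Gamma\mathbb B\subset CZ(\beta)$ and
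$$\sqrt{\kappa/d}\,Z(\nu)\subset C\sqrt\kappa\,A_\nu\mathbb B\subset C\sqrt\kappa\,Z(\beta).$$
Then $\beta$ and a basic completion of least mass would contradict (H).

## 9. Lowering the cost

### 9.1. Changing signs

Throughout this subsection, $b$ is a $k$-rigid frame of precision $k$.

**Lemma 9.1 (A rigid pair).** *Let $w\ge0$ be weights of bounded cost on the atoms of $b$. There are weights $e\ge b/L$ on these atoms with $\operatorname{cost}(e)\le1$, and a basis $\alpha_0$ completing $b_0=w+e$, such that both $b_0$ and $\alpha_0$ are $Ck$-rigid and $m(\alpha_0)\le\operatorname{cost}(w)+1$.*

*Proof.* Add to $w$ a generic perturbation of $b/L$ that has cost at most $\frac12$. The resulting basis $b_1$ is rigid. Let $\alpha$ be a basis of least mass that completes it. By Proposition 6.1(c), $\alpha$ is a frame of precision $Ck$ for a scaled design. Theorem 8.1, applied to $\alpha$ with the completion $b_1$, gives rigid weights on the atoms of $\alpha$ and a completion on the atoms of $b$. Divide this pair by a bounded number so that its mass is at most $\frac12$, and add it to $(\alpha,b_1)$. ∎

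The next result shows that the absolute values of the coordinates of a cheap vector can also be supplied cheaply.

**Proposition 9.2 (Changing signs).** *Let $z=V\lambda+Vy$, where $\lambda\ge0$ has bounded mass and at most $k$ atoms, and $y$ is a vector of signed weights on $b$ with $\operatorname{cost}(|y|)$ bounded. Suppose that $\pm z\in R\operatorname{conv}Q$, where $R\ge1$ is bounded.*

(a) *Some basis $\chi$ with $\operatorname{cost}(\chi)\le CR$ satisfies $|y|\preceq_{Ck}\chi$.*

(b) *Some $Ck$-simple polyhedron $K$ satisfies $\pm V(u|y|)\in CR\operatorname{conv}Q$ for all $u\in K\cap\square$.*

*Proof.* Put $J=\{j:y_j<0\}$, and apply Lemma 9.1 with $w=y_-$. Fix a small $t>0$ with $1/t$ bounded. Consider the pairs $(\alpha,s)$, where $\alpha\ge0$ lives on the atoms of $\alpha_0$ and $s$ lives on $J^c$, such that
$$s\ge-t\,b_0|_{J^c}\qquad\text{and}\qquad V\alpha+V(b_0|_J)+Vs=0.$$
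The pair $(\alpha_0,b_0|_{J^c})$ is feasible. Take a vertex that minimizes $m(\alpha)+\sum s_j$. Both $\alpha$ and $|s|$ have bounded mass.

The system $\alpha+t\alpha_0$ has the completion $b_0|_J+s+tb_0$. By the rigidity of $\alpha_0$, at most $Ck$ of the constraints on $s$ are tight. A vertex has at most $d$ slack inequalities, so $\#\alpha\le|J|+Ck$. The system
$$\rho=\lambda+\alpha+\big(y_++s+2b_0|_{J^c}\big)$$
therefore has at most $d+Ck$ atoms. It also satisfies $V\rho-z\in2Z(e)$, and its weights on $J^c$ are at least $y_++b_0$.

The basis $b_1=b_0|_J+s+2tb_0$ is at least $tb_0$, so it is rigid. It has the completion $\alpha+2t\alpha_0$. Proposition 6.1(c), applied to $b_1$ and then to $\alpha_0$, gives
$$b_0|_J\preceq_{Ck}C(\alpha+2t\alpha_0)\preceq_{Ck}C\alpha+Ct\,b_0.$$
For small $t$, we obtain $b_0\preceq_{Ck}C\rho+\frac12b_0$. Lemma 5.1(a) absorbs the last term. Thus $b_0+|y|\preceq_{Ck}C\rho$.

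In particular, the atoms of $\rho$ span all but $Ck$ dimensions. Take a maximal independent subfamily and extend it to a basis with tiny weights. The result is a frame of precision $Ck$ for a scaled design. By Theorem 8.1, we can add generic weights of cost at most one to $\rho$ and obtain a $Ck$-rigid system $\rho'$. Let $\chi$ be a basis of least mass that completes $\rho'$. Since $\pm V\rho'\in CR\operatorname{conv}Q$, its cost is at most $CR$. Proposition 6.1(c) proves (a) for a constant multiple of $\chi$.

For (b), define $\Delta(u)$ on the atoms of $\alpha_0$ by $V\Delta(u)=\frac12V(uy_-)$. Put
$$q(u)=\tfrac12uy_++\frac{\alpha}{\alpha+2t\alpha_0}\,\Delta(u),$$
and define $\Delta'(u)$ on the atoms of $\chi$ by $V\Delta'(u)=\frac12Vq(u)$. Let
$$K=\{u:\ |\Delta(u)|\le\alpha+2t\alpha_0,\ \ |\Delta'(u)|\le\chi\}.$$
On $K\cap\square$, we have $|uy_-|\le b_1$ and $|q(u)|\le\rho'$. Two applications of Proposition 6.1(b) show that $K$ is $Ck$-simple. On the same set, $V(u|y|)\in4Z(\chi)+4tZ(\alpha_0)$. It remains to choose $t$ so that $t\operatorname{cost}(\alpha_0)\le1$. ∎

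### 9.2. From an expensive frame to a cheap one

A balanced system is *$l$-split* if it is the concatenation of two $l$-rigid systems $\mu_1,\mu_2$ and at most $l$ further atoms.

**Theorem 9.3 (Cost reduction).** *Let $\beta$ be a frame of precision $l\ge1$ with $\operatorname{cost}(\beta)\le R$, where $R\ge2$ is bounded. Suppose that $\beta$ covers a matrix $A$ with defect $l$ and that $A\square\subset C\operatorname{conv}Q$.*

(a) *Some basis $\chi$ of cost at most $C\sqrt{\log R}$ covers $A$ with defect $Cl$ and satisfies $\beta/R\preceq_{Cl}\chi$.*

(b) *If $\mu$ is $l$-split, we can also arrange that $\mu\preceq_{Cl}\chi$, at an additional cost of $Cm(\mu)$.*

*Proof.* A bounded number of halvings, followed by Theorem 8.1, gives a $k$-rigid frame $b$ of precision $k$, where $1\le k\le l/R^3$. Here we have used Remark 8.1. Let $w$ be the restriction of $\beta$ to the atoms of $b$. Only $Cl$ atoms are lost. Hence $A=A_wG$ on a subspace $Y$ of codimension at most $Cl$, where $G$ has rows $G_j\in\mathbb B$.

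*Step 1: A random vector.* Apply Lemma 6.4 to $b$ with $F_j(u)=w_j\langle G_j,u\rangle^2$. Let $u$ be the projection of $\varphi(g)$ onto the resulting set, and put $y=w\,Gu$. Then $Vy=Au$. The weights $|y|\le w+F(u)$ have bounded cost, so Proposition 9.2 applies to $y$ with an absolute constant in place of its parameter $R$. Since $u$ is an odd Lipschitz function of $g$, Poincaré's inequality gives $\mathbb Ey_j^2\le Cw_j^2$.

The matrix $M=\mathbb E\,ug^T$ differs from $cI$ by a matrix of squared Frobenius norm at most $Cl$. Therefore $MM^T\succeq c\,\Pi$ for some $\Pi$ of corank at most $Cl$. Let $g_j$ be the component of $g$ in the direction of $M^TG_j$. Splitting the expectation according to whether $|g_j|\le C\sqrt{\log R}$, we obtain
$$c\,w_j\|\Pi G_j\|_2\le w_j\|M^TG_j\|_2=\mathbb E\,y_jg_j\le C\sqrt{\log R}\;\mathbb E|y_j|+w_j/R.$$
Thus a constant multiple of $W=\sqrt{\log R}\;\mathbb E|y|+w/R$ covers $A$ with defect $Cl$.

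*Step 2: The split system.* For (b), adjoin the indicator vectors of $\mu_1$ and $\mu_2$ to $\Gamma$ as two further columns, and rescale, before applying Theorem 8.1. That theorem gives $V\mu_i\in CZ(b+\lambda)$ and $V\lambda\in Z(b)$. By adding a multiple of $\lambda$, we can write
$$-V\mu_i=V\lambda^{(i)}+Vy^{(i)},\qquad0\le\lambda^{(i)}\le C\lambda,\qquad|y^{(i)}|\le Cb.$$
Apply Lemma 9.1 to $y^{(i)}_-$, and call its perturbation $e^{(i)}$. Then $\lambda^{(i)}+y^{(i)}_++e^{(i)}+\alpha_0$ completes $\mu_i$. Proposition 6.1(c), applied to $\mu_i$ and to $\alpha_0$, yields
$$\mu_i\preceq_{Cl}C\big(|y^{(i)}|+e^{(i)}\big).$$
Add $|y^{(i)}|+e^{(i)}$ to $W$ for $i=1,2$. Since $\pm V\mu_i\in m(\mu)\operatorname{conv}Q$, Proposition 9.2 applies to each $y^{(i)}$.

*Step 3: Aligning the signs.* Draw one uniform sign vector $\sigma$, independent of $g$. Combine Proposition 9.2(b) with Lemmas 4.1 and 4.2(a). For each value of $y$, we obtain $u'\in\square$ such that
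$$\pm V(u'|y|)\in C\operatorname{conv}Q\qquad\text{and}\qquad\mathbb E_\sigma\|u'-\sigma/20\|_2^2\le Ck.$$
In the same way, we obtain $u^{(i)}$ for $y^{(i)}$. Put
$$y'=\sqrt{\log R}\;\mathbb E_g\big[u'|y|\big]+\frac{\sigma w}{20R}+\sum_{i=1,2}\Big(u^{(i)}|y^{(i)}|+\frac{\sigma e^{(i)}}{20}\Big),$$
omitting the sum in case (a). Then $|y'|\le W$, and $W$ has bounded cost. Moreover,
$$\pm Vy'\in C\big(\sqrt{\log R}+m(\mu)\big)\operatorname{conv}Q,$$
without the term $m(\mu)$ in case (a).

Because $\mathbb Ey_j^2\le Cw_j^2$ and $W\ge w/R$, Cauchy–Schwarz gives $|y'_j|\ge W_j/50$ unless
$$\mathbb E_g(u'_j-\sigma_j/20)^2\ge c/R^3\qquad\text{or}\qquad|u^{(i)}_j-\sigma_j/20|\ge c\ \text{ for some }i.$$
For a suitable $\sigma$, at most $CR^3k\le Cl$ coordinates are exceptional. Proposition 9.2(a), applied to $y'$, now gives a basis $\chi$ of the required cost with $W\preceq_{Cl}\chi$. Lemma 5.2 transfers the covering of $A$ to $C\chi$. ∎

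## 10. Proof of the main theorem

We need one last ingredient, which shows that a ball of small dimension is cheap.

**Lemma 10.1 (Gaussian probing).** *For each subspace $D\subset\mathbb R^d$, there is a balanced system $\nu$ with $\#\nu\le Cd$, $m(\nu)\le C$, and $\mathbb B\cap D\subset\sqrt{\dim D/d}\;Z(\nu)$.*

*Proof.* Let $g$ be a standard Gaussian vector in $D$. Choose a system $\pi(g)$ with sum $g$ and mass at most $\|g\|_2/\sqrt d$. Then $\nu_0=\mathbb E\pi(g)$ is balanced, has mass at most $\sqrt{\dim D/d}$, and satisfies $N_{\nu_0}(\zeta)\ge\mathbb E|\langle g,\zeta\rangle|$.

Apply (F2) in $\mathbb R^{d+1}$ to the weighted vectors $(v_j,1)$. This leaves $Cd$ atoms and preserves both the mass and the zonotope up to a factor of two. The new sum lies in $2Z(\nu_0)$, so there is a basic completion of mass at most $4m(\nu_0)$. Add it and rescale. ∎

*Proof of Theorem 1.1.* Let $C_0$ be a large absolute constant. In this proof, $C$ does not depend on $C_0$, and "bounded" means bounded in terms of $C_0$.

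A *state* is a triple $(\mu,S,\kappa)$, where $0\prec S\preceq I$ is a $d\times d$ matrix, $\kappa\ge1$, and $\mu$ is a $\kappa$-split system of mass at most $C_0$ that covers $S$. The bounds in the definition of rigidity are a fixed function of $C_0$. To obtain an initial state, apply Lemma 10.1 with $D=\mathbb R^d$, take $\mu_1=\mu_2=\nu$ and $\kappa=Cd$, and let $S$ be a small multiple of the identity.

We show that every state leads to another in which the nonnegative potential
$$\kappa+\log_2\det S^{-1}$$
is smaller by at least $\frac12$. This is impossible, so (H) must fail.

*Step 1: A design.* Let $D$ be the span of the eigenvectors of $S$ with eigenvalues less than $\frac12$. Put $\kappa'=\max\{\kappa,\dim D\}$, and take $\nu$ from Lemma 10.1. Since $\frac12\mathbb B\subset S\mathbb B+(\mathbb B\cap D)$, the systems $\mu,\nu$ form a design with parameter $\kappa'$, where $A_\mu\Gamma=S$.

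*Step 2: A frame of precision $C\kappa'$ and cost $CC_0$.* Any basis with tiny weights is a frame of precision $d$. Fix a small absolute $\varepsilon$ and then a large absolute $C_4$. Suppose that we have a frame of precision $n\ge\kappa'/\varepsilon$ and cost at most $C_4C_0$.

Halving gives a frame of precision $l=\lfloor\varepsilon n\rfloor\ge\kappa'$ and cost at most $R=\varepsilon^{-C}C_4C_0$. Apply Theorem 9.3(b) with $A=A_\nu$. We obtain a frame of precision $Cl\le n/2$ and cost at most $C(\sqrt{\log R}+C_0)\le C_4C_0$. Iterate until the precision is below $\kappa'/\varepsilon$.

*Step 3: Enlarging the ellipsoid.* Let $A=\min\{2S,I\}$, defined spectrally. Then $2\mu$ covers $A$, and $A\square\subset\sqrt d\,\mathbb B\subset\operatorname{conv}Q$. Perform $O(\log C_0)$ further halvings, and use Lemma 5.2. We obtain a frame that covers $A$, with both precision and defect at most $l$ and with cost at most $R$, where
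$$1\le l\le C\kappa'/C_0\qquad\text{and}\qquad R=C_0^{\,C}.$$
The lower bound on $l$ comes from Remark 8.1.

Theorem 9.3(a) gives a basis $\chi$ of cost at most $C\sqrt{\log C_0}$ that covers $A\Pi$ for some $\Pi$ of corank at most $Cl$. This basis is also a frame of precision $Cl$ for the design divided by $R'=CR$. Apply Theorem 8.1 to obtain $b\ge\chi$ and $\lambda$, so that $b+\lambda$ covers $S/R'$. Write $V\lambda=Vs$ with $|s|\le b$. Apply Lemma 9.1 with $w=2b$, and put
$$\mu'=2\big((b_0-s)+\alpha_0+\lambda\big).$$

This system is balanced and $Cl$-split. Its mass is at most $C\sqrt{\log C_0}\le C_0$. Its rigidity bounds depend only on $R'$ and on these masses, so they are independent of the bounds for the previous state. It covers the matrix $[\,A\Pi\ \ S/R'\,]$.

Define $S'\succ0$ by
$$(S')^2=A\Big(\Pi+\frac{I-\Pi}{(2R')^2}\Big)A .$$
Then $(S')^2\preceq I$ and $(S')^2\preceq A\Pi A+(S/R')^2$. Hence $\mu'$ covers $S'$, and $(\mu',S',Cl)$ is a state. Furthermore,
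$$\det S'\ge2^{\dim D}\,(2R')^{-Cl}\det S.$$
The potential therefore changes by at most
$$Cl\log_2(4R')-\kappa-\dim D\le\Big(\frac{C\log C_0}{C_0}-1\Big)\kappa'\le-\frac12,$$
provided that $C_0$ is large enough.

Once $C_0$ is fixed, every bounded quantity above is at most an absolute constant. Thus (H) fails for an absolute $L_*$. Some $2d$ points of $Q$ have a convex hull containing $\mathbb B/(2L_*)$, and undoing the normalization of §3.1 completes the proof. ∎
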